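\documentclass[12pt]{amsart}
\usepackage[a4paper,margin=26mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,hyperref}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\e}{\mathrm{e}}
\DeclareMathOperator{\cont}{cont}
\newcommand{\eps}{\varepsilon}
\newcommand{\abs}[1]{\left| #1 \right|}
\newcommand{\norm}[1]{\left\| #1 \right\|}
\newcommand{\floor}[1]{\left\lfloor #1 \right\rfloor}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bl}{\mathbf{l}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fm}{\mathfrak{m}}
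\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cA}{\mathcal{A}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{Digital functions along Sparse Sets of Prime Numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  Mauduit and Rivat solved Gelfond's problem on the sum of digits of
  primes, and Drmota and Rivat recently treated squares of primes in
  large prime bases. We prove a Prime Number Theorem for strongly
  $q$-multiplicative functions along the primes $p=a^2+b^4$ of
  Friedlander and Iwaniec, and along the prime values of any
  irreducible binary cubic form, such as Heath-Brown's $p=x^3+2y^3$.
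  It holds in every base, and for the digits of $P(p)$ where $P$ is a
  polynomial of any degree. In particular the sum of digits of $P(p)$
  is well distributed in residue classes on these sets of primes.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $s_q(n)$ be the sum of the digits of $n$ in base $q\ge2$. Gelfond
\cite{Ge} asked whether $s_q$ is well distributed modulo every $m$
coprime to $q-1$ along the primes, and along the values of a
polynomial. Mauduit and Rivat gave a positive answer for the primes
\cite{MR10} and for the squares \cite{MR09}. Polynomials of higher
degree were treated by Drmota, Mauduit and Rivat \cite{DMR} in large
prime bases, and Spiegelhofer \cite{Sp23} settled the Thue--Morse
sequence along the cubes. The theorem on primes has been extended to
automatic sequences \cite{Mu} and, recently, to several bases
\cite{bases} and to linear patterns \cite{Me}.

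Drmota and Rivat \cite{DR} combined the two problems. For rational
$\gamma$ with $(q-1)\gamma\notin\Z$ they obtained a power saving in
\[
  \sum_{n\le x}\Lambda(n)\exp(2\pi i\gamma s_q(n^2)),
\]
provided that $q$ is a prime which is large in terms of the denominator
of $\gamma$. The size condition comes from the $L^1$ norm of a Fourier
transform. They suggest that such a Prime Number Theorem should hold
along every polynomial.

In these theorems the primes are sifted from all the integers. Much
less is known about primes in a sparse sequence. Two celebrated results
establish the existence of such primes. Friedlander and Iwaniec
\cite{FI} proved that
\begin{equation}\label{eq:FI}
  \sum_{\substack{a,b\ge1\\ a^2+b^4\le X}}\Lambda(a^2+b^4)
  \sim \frac4\pi\Bigl(\int_0^1\sqrt{1-t^4}\,dt\Bigr)X^{3/4}.
\end{equation}
Heath-Brown \cite{HB} proved that, for certain constants
$c_0,\sigma_0>0$ and $\eta=(\log Y)^{-c_0}$,
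\begin{equation}\label{eq:HB}
  \#\{Y<x,y\le(1+\eta)Y:\ x^3+2y^3\text{ is prime}\}
  \sim\sigma_0\frac{\eta^2Y^2}{3\log Y},
\end{equation}
and Heath-Brown and Moroz \cite{HBM} extended this to other irreducible
cubic forms. These polynomials take only $O(X^{3/4})$ and $O(X^{2/3})$
values up to $X$. To our knowledge the distribution of the sum of
digits of these primes has not been determined, even for the parity of
$s_2(p)$.

We solve Gelfond's problem for both sets of primes, in every base and
along every polynomial.

\begin{theorem}\label{th:digits}
  Let $q\ge2$ and $m\ge1$ satisfy $\gcd(m,q-1)=1$, let $r\in\Z$, and
  let $P\in\Z[x]$ be non-constant with $P(\N)\subseteq\N$. Among the
  pairs of positive integers $(a,b)$ for which $p=a^2+b^4\le X$ is
  prime, the proportion of those with
  \[
    s_q(P(p))\equiv r \bmod m
  \]
  tends to $1/m$ as $X\to\infty$. The same holds, as $Y\to\infty$, for
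  the pairs $(x,y)$ counted in \eqref{eq:HB} and $p=x^3+2y^3$.
\end{theorem}

For example, half of the primes $a^2+b^4$ have an even number of ones
in their binary expansion, and the same is true of their $k$-th powers
for each $k$. We do not obtain a rate of convergence.

\subsection*{Proof strategy and plan of the paper}

Harman's sieve \cite{Ha} reduces the problem to sums of type II and
type I (Sections~\ref{sec:II} to~\ref{sec:end}). We open the type II
sums with the changes of variables of \cite{FI} and \cite{HB}. The
cancellation in those papers comes from the coefficients of the sums.
Here it comes from the digits: we show that the resulting
configurations are filled by arithmetic progressions of length
$N=X^\eps$. On each progression we meet digital functions of up to four
polynomials, whose coefficients are arbitrarily large powers of $N$.

Such sums are estimated in Section~\ref{sec:short}. We build on
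Spiegelhofer's idea \cite{Sp20}, which develops the truncation method
of \cite{MR09,MR10}, of removing windows of digits one after another
until a Gowers norm remains. That argument needs a linear polynomial,
and in \cite{Sp23} the cubes are first reduced to the linear case. We
handle any degree by giving each window its own variable and lowering
the degree of the window in that variable only. Each step subdivides
one window and shortens all the ranges, and the process ends after
boundedly many steps. A random dilation of one further variable keeps
the last window non-degenerate. The tools are collected in
Section~\ref{sec:prelim}.

\subsection*{Notation and basic definitions}

We write $\N=\{0,1,\dots\}$, $\T=\R/\Z$, $\e(x)=\exp(2\pi ix)$ and
$[T]=\{1,\dots,\floor T\}$. The distance from $x$ to $\Z$ is $\norm x$.
The symbol $\E$ denotes an average or an expectation, and $\mathcal C$
is complex conjugation. The norm of an ideal $\fn$ is $|\fn|$. The
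content $\cont(v)$ of a non-zero vector in a lattice is the largest
integer dividing it, and $v$ is primitive if $\cont(v)=1$. In
exponents, $c$ is a positive constant that may change from line to
line.

\begin{definition}
  A function $f$ from $\N$ to the unit circle is strongly
  $q$-multiplicative if $f(aq+b)=f(a)f(b)$ for $a\in\N$ and $0\le b<q$.
  As in \cite{DR}, it is proper unless $f(n)=\e(\gamma n)$ with
  $(q-1)\gamma\in\Z$.
\end{definition}

Throughout, $q\ge2$ is any integer and $f$ is a fixed proper strongly
$q$-multiplicative function.

\section{Statement of the results}

Let $P$ be as in Theorem~\ref{th:digits}, with degree $d_0$ and leading
coefficient $p_0$. For $\theta\in\R$ put
\[
  g(n)=f(P(n))\e(\theta n).
\]
Our main result is the following.

\begin{theorem}\label{th:main}
  \textup{(i)} Uniformly in $\theta$, as $X\to\infty$,
  \[
    \sum_{\substack{a,b\ge1\\a^2+b^4\le X}}
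    \Lambda(a^2+b^4)\,g(a^2+b^4)=o(X^{3/4}).
  \]
  \textup{(ii)} Let $F\in\Z[x,y]$ be a primitive irreducible cubic form
  and let $B_0\ge1$. Let $\mathcal R\subseteq[-Y,Y]^2$ be a rectangle
  of area $|\mathcal R|\ge Y^2(\log Y)^{-B_0}$ on which $F\ge Y^3/B_0$.
  Uniformly in $\theta$ and $\mathcal R$, as $Y\to\infty$,
  \[
    \sum_{(x,y)\in\mathcal R\cap\Z^2}\Lambda(F(x,y))\,g(F(x,y))
    =o(|\mathcal R|).
  \]
\end{theorem}

The estimate behind this theorem concerns polynomials with very large
coefficients. Some hypothesis is needed for these, since
$s_2((2^L+1)t^2)$ is even whenever $t^2<2^L$. It turns out that only
the leading coefficients matter.

\begin{definition}\label{def:generic}
  Let $N\ge2$ and $0<\delta\le1/100$.
  \begin{itemize}
  \item An integer $\gamma$ is $(N,\delta)$-regular if $\gamma\ne0$ and
    there are no integers $\lambda\ge0$, $1\le b\le N^\delta$, $m\ne0$
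    with $0<|b\gamma q^{-\lambda}-m|\le N^{-1/8}$.
  \item A real number $x$ is $(N,\delta)$-resonant if
    $|\frac baq^jx-1|\le N^{-1/8}$ for some integers $j,a,b$ with
    $1\le|a|,|b|\le N^\delta$.
  \item A tuple of integers $(\gamma_1,\dots,\gamma_r)$ is
    $(N,\delta)$-generic if $\gamma_1$ is regular and, for each
    $s\ge2$, the integer $\gamma_s$ is regular or zero and
    $\gamma_s/\gamma_1$ is not resonant.
  \end{itemize}
\end{definition}

\begin{theorem}\label{th:short}
  Let $d\ge2$, $r\ge1$, $A\ge1$ and $0<\delta\le1/100$. There is
  $\sigma>0$ with the following property. Let $P_1,\dots,P_r\in\Z[t]$
  have degree at most $d$, and suppose that their coefficients
  $\gamma_1,\dots,\gamma_r$ of $t^d$ form an $(N,\delta)$-generic
  tuple. Let $I\subseteq[N]$ be an interval on which
  $0\le P_s\le N^A$ for all $s$. Let $f_1=f$ and
  $f_2,\dots,f_r\in\{f,\overline f\}$, and let $P_0\in\R[t]$ have
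  degree at most $d$. Then
  \[
    \sum_{t\in I}\e(P_0(t))\prod_{s=1}^rf_s(P_s(t))\ll N^{1-\sigma}.
  \]
  Both $\sigma$ and the implied constant depend only on
  $q,f,d,r,A,\delta$.
\end{theorem}

The exponent $\sigma$ is extremely small and we do not compute it. A
fixed non-zero integer is regular for large $N$, so the theorem applies
to a single fixed polynomial, as in Gelfond's question. What the sparse
primes require is the uniformity.

We shall use Theorem~\ref{th:short} as follows. Let $\cL$ be a set of
lattice points with $\cL+v=\cL$, and let $J$ be a function of finite
support on $\cL$. Suppose that for each $\bx\in\cL$ the function
$t\mapsto J(\bx+tv)$ vanishes outside $O(1)$ intervals, on which it is
a summand as in Theorem~\ref{th:short}. Since
$\sum_\bx J(\bx)=\sum_\bx\E_{t\in[N]}J(\bx+tv)$, we get
\begin{equation}\label{eq:lines}
  \sum_{\bx\in\cL}J(\bx)\ll N^{-\sigma}\,
  \#\{\bx\in\cL:\ J(\bx+tv)\ne0\text{ for some }t\in[N]\}.
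\end{equation}

\section{Preliminaries}\label{sec:prelim}

\subsection{Weyl sums and small fractional parts}

\begin{lemma}\label{le:weyl}
  There is $C=C(n,d)$ with the following property. Let $0<\eta<1/2$ and
  $T_1,\dots,T_n\ge\eta^{-C}$. Let $Q=\sum c_\be\bt^\be$ be a real
  polynomial of degree at most $d$ with
  $|\E_{\bt\in[T_1]\times\dots\times[T_n]}\e(Q(\bt))|\ge\eta$. Then
  some integer $1\le l\le\eta^{-C}$ satisfies
  $\norm{lc_\be}\le\eta^{-C}T_1^{-e_1}\cdots T_n^{-e_n}$ for all
  $\be\ne0$.
\end{lemma}
\begin{proof}
  This is Proposition 2.2 of the erratum to \cite{GT}. It is stated
  there in the binomial basis. Changing the basis multiplies $l$ by a
  bounded integer.
\end{proof}

For $0<\rho\le1/20$, call a real number $\xi$ \emph{$(T,\rho)$-minor}
if $\norm{l\xi}\ge T^{-2/3}$ for $1\le l\le T^\rho$. In that case
$a\xi$ is $(T,\rho/2)$-minor for $1\le|a|\le T^{\rho/2}$. If some
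non-constant coefficient of $Q$ is $(T,\rho)$-minor,
Lemma~\ref{le:weyl} gives
\begin{equation}\label{eq:weyl}
  \E_{\bt\in[U]^n}\e(Q(\bt))\ll T^{-\rho/C}\qquad(U\ge T^{3/4}).
\end{equation}

\begin{lemma}\label{le:heilbronn}
  There is $C=C(n,d)$ such that for $0<\eta<1/2$, $1\le e\le d$ and
  $\beta_1,\dots,\beta_n\in\R$, some integer $1\le D\le\eta^{-C}$
  satisfies $\norm{\beta_iD^e}\le\eta$ for all $i$.
\end{lemma}
\begin{proof}
  The case $n=1$ is a classical theorem of Vinogradov, see \cite{Sc}.
  In general choose $D_1$ with
  $\norm{\beta_1D_1^e}\le\eta^{1+dC(n-1,d)}$, apply the case $n-1$ to
  $\beta_2D_1^e,\dots,\beta_nD_1^e$, and multiply the two integers.
\end{proof}

\subsection{Two uses of the Fej\'er kernel}

For an integer $M\ge2$ let
\[
  K_M(x)=\frac1M\sum_{|b|<M}\Bigl(1-\frac{|b|}M\Bigr)\e(bx)
  =\frac{\sin^2\pi Mx}{M^2\sin^2\pi x}.
\]
Then $\sum_{j\bmod M}K_M(x-j/M)=1$. The \emph{$M$-rounding} of $x$ is
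the random point $\tilde x\in\T$ which equals $j/M$ with probability
$K_M(x-j/M)$.

\begin{lemma}\label{le:round}
  We have $\norm{\tilde x-x}\le M^{-1/2}$ with probability
  $1-O(M^{-1/2})$. Let $u$ be a random variable, and let the
  coordinates of $\bx(u)\in\R^n$ be rounded independently. Then for any
  bounded function $H$,
  \[
    \abs{\E H(u,\tilde\bx(u))}\le M^n\max_{\mathbf y}
    \max_{\substack{\mathbf b\in\Z^n\\|b_i|<M}}
    \abs{\E_uH(u,\mathbf y)\e(\mathbf b\cdot\bx(u))},
  \]
  where $\mathbf y$ runs over the $M^n$ possible rounded vectors.
\end{lemma}
\begin{proof}
  The first claim follows from $K_M(x)\ll(M\norm x)^{-2}$. For the
  second, write the expectation as
  $\sum_{\mathbf y}\E_uH(u,\mathbf y)\prod_iK_M(x_i(u)-y_i)$ and note
  that the Fourier coefficients of $K_M$ are non-negative with sum $1$.
\end{proof}

\begin{lemma}\label{le:invariance}
  Let $\mathbb S$ be a closed subgroup of $\T^n$ containing the
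  diagonal. Let $\bY$ be a random point of $\T^n$, and let $\bZ$ be
  uniform on $\mathbb S$ and independent of $\bY$. Cut each factor $\T$
  into at most $V$ arcs, where $V\ge2$, and let $\Psi$ be bounded by
  $1$ and constant on the products of these arcs. Suppose that
  $|\E\e(\bl\cdot\bY)|\le V^{-5n}$ for each $\bl\in\Z^n$ with
  $|l_i|\le V^4$ that does not annihilate $\mathbb S$. Then
  \[
    \E\Psi(\bY)=\E\Psi(\bY+\bZ)+O_n(1/V).
  \]
\end{lemma}
\begin{proof}
  Let $\Psi_1$ be the Fej\'er mean of $\Psi$ of order
  $\lceil V^4\rceil$ in each variable. Comparing Fourier series gives
  $\E\Psi_1(\bY)-\E\Psi_1(\bY+\bZ)\ll V^{4n}V^{-5n}$. We have
  $\Psi-\Psi_1\ll V^{-2}$ unless some coordinate is within $V^{-2}$ of
  an endpoint of an arc. That event has probability $O(1/V)$: for
  $\bY+\bZ$ because its coordinates are uniform, and for $\bY$ by the
  Erd\H os--Tur\'an inequality.
\end{proof}

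\subsection{Carry properties}

The next lemma recovers $f(n)$ from approximate information on each
block of digits. It has no exceptional set.

\begin{lemma}\label{le:carry}
  Let $0=\lambda_0<\dots<\lambda_k$ be integers and put
  $V_j=q^{\lambda_j-\lambda_{j-1}}$. There are functions
  $\Phi_{\nu,j}$, for $1\le\nu\le11^k$ and $1\le j\le k$, such that
  \[
    f(n)=\sum_\nu\prod_{j=1}^k\Phi_{\nu,j}(x_j)
  \]
  whenever $0\le n<q^{\lambda_k}$ and
  $\norm{x_j-nq^{-\lambda_j}}\le1/(10V_j)$ for all $j$. Each
  $\Phi_{\nu,j}$ is a translate of a function
  $\mathbf 1_{\mathcal J}(\{x\})f(\floor{V_j\{x\}})$, where
  $\mathcal J$ is an interval, possibly empty, with endpoints in
  $V_j^{-1}\Z$.
\end{lemma}
\begin{proof}
  Put $y_j=\{nq^{-\lambda_j}\}$. The blocks of digits of $n$ are
  $B_j=V_jy_j-y_{j-1}$, and $f(n)=\prod f(B_j)$. Starting from $z_0=0$,
  define
  \[
    B_j'=\floor{V_j\Bigl\{x_j+\frac{1/2-z_{j-1}}{V_j}\Bigr\}},
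    \qquad
    z_j=\frac1{10}\floor{\frac{10(B_j'+z_{j-1})}{V_j}}.
  \]
  If $|z_{j-1}-y_{j-1}|\le\frac14$, then $B'_j=B_j$ because
  $\frac14+\frac1{10}<\frac12$, and hence
  $|z_j-y_j|\le\frac18+\frac1{10}<\frac14$. So $B'_j=B_j$ for all $j$.
  Now sum over all $(z_1,\dots,z_k)\in\{0,\frac1{10},\dots,1\}^k$,
  inserting the indicator functions of the recursion for $z_j$. Given
  $z_{j-1}$ and $z_j$, the recursion restricts $B_j'$ to an interval.
\end{proof}

\subsection{Gowers norms}

For a function $\phi$ on a finite cyclic group let
\[
  \norm\phi_{U^s}^{2^s}=\E_{x,h_1,\dots,h_s}
  \prod_{\omega\in\{0,1\}^s}\mathcal C^{|\omega|}
  \phi(x+\omega\cdot\mathbf h).
\]
The $U^2$ norm bounds every Fourier coefficient. By the
Gowers--Cauchy--Schwarz inequality, the average does not increase in
modulus if each copy of $\phi$ is replaced by a translate
\cite[Chapter 11]{TV}. Let $\phi_w$ be the function on $\Z/q^w\Z$ that
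agrees with $f$ on $\{0,\dots,q^w-1\}$. The following estimate is
essentially due to Konieczny \cite{Ko} and to Fan and Konieczny
\cite{FK}. We include a short proof.

\begin{lemma}\label{le:gowers}
  For each $s\ge2$ there is $c>0$ such that
  $\norm{\phi_w}_{U^s}\ll q^{-cw}$.
\end{lemma}
\begin{proof}
  We claim that
  $\zeta=\prod_\omega\mathcal C^{|\omega|}f(x+\omega\cdot\mathbf h)$
  differs from $1$ for some $(x,\mathbf h)\in\N^{s+1}$. Otherwise
  $f=\e(Q)$ for a polynomial $Q$ of degree less than $s$. Let $q^j>s$.
  Then $Q(q^ja+b)-Q(a)-Q(b)$ is an integer for $0\le b<q^j$, hence for
  all $b\in\N$. Taking $b=q^jb'$ gives $f(a+b')=f(a)f(b')$. Since
  $f(q)=f(1)$, this contradicts the assumption that $f$ is proper.

  Fix such a point, and fix $\ell$ with
  $q^\ell>\max(s,x+h_1+\dots+h_s)$. Take a random point of
  $\{0,\dots,q^w-1\}^{s+1}$ and cut the digit positions into blocks of
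  length $2\ell$. Call a block free if the digits in it spell $0$ or
  $q^\ell(x,\mathbf h)$. In each of the $2^s$ sums, the carry entering
  a block is at most $s$. A free block absorbs this carry in its lower
  half and emits none. Switching a free block from the first pattern to
  the second therefore multiplies the product by $\zeta$. Conditioning
  on the set of free blocks and on all other digits, we obtain
  \[
    \norm{\phi_w}_{U^s}^{2^s}\le
    \E\abs{(1+\zeta)/2}^{\#\{\text{free blocks}\}}.
  \]
  The $\floor{w/2\ell}$ blocks are free independently and with a fixed
  positive probability.
\end{proof}

\subsection{Generic values of polynomials}

\begin{lemma}\label{le:generic}
  \textup{(i)} Let $\Gamma\in\Z[x_1,\dots,x_n]$ be non-zero with
  $\Gamma(0)=0$. There is $\kappa=\kappa(\Gamma)>0$ such that, if
  $\delta\le\kappa$ and $N\le X_i\le N^A$, then $\Gamma(\bx)$ is
  $(N,\delta)$-regular for all but a proportion $O(N^{-\kappa})$ of the
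  integer points with $|x_i|\le X_i$.

  \textup{(ii)} Let $\mathcal G$ be the set of points of a coset of
  $m\Z^n$ with $|x_i|\le X_i$, where $X_i\ge mN$. Let $Q$ be a real
  polynomial of degree at most $d$ with $Q(0)=0$, whose non-zero values
  on $\mathcal G$ have modulus in $[N^{-A},N^A]$. There is
  $\kappa=\kappa(d)>0$ such that, if $\delta\le\kappa$, then $Q(\bx)$
  is $(N,\delta)$-resonant for a proportion $O(N^{-\kappa})$ of
  $\bx\in\mathcal G$, uniformly in $Q$ and $m$.
\end{lemma}
\begin{proof}
  Let $\mathcal G$ be as in (ii), let $Q$ have degree at most $d$ with
  $Q(0)=0$, and let $y\ne0$. The supremum of $|Q-y|$ on the real box is
  at least $|y|$. By the Remez inequality of \cite{BG}, the subset
  where $|Q-y|\le\eta|y|$ has relative measure $O(\eta^{1/d})$.
  Davenport's principle \cite{Dav} then gives
  \begin{equation}\label{eq:remez}
    \#\{\bx\in\mathcal G:|Q(\bx)-y|\le N^{-1/8}|y|\}
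    \ll(N^{-1/(8d)}+N^{-1})\,\#\mathcal G.
  \end{equation}
  This proves (ii), since only $O(N^{2\delta}\log N)$ numbers
  $y=aq^{-j}/b$ are relevant.

  In (i), the zeros of $\Gamma$ have proportion $O(1/N)$, and there are
  $O(N^\delta\log N)$ relevant pairs $(b,\lambda)$. Fix one and put
  $\xi=bq^{-\lambda}$. It suffices to show that
  $0<|\xi\Gamma(\bx)-y|\le N^{-1/8}$ with $y\in\Z\setminus\{0\}$ holds
  for a proportion $O(N^{-c})$, with $c=c(\Gamma)$. If this ever
  happens, then $q^{-\lambda}\le N^{-1/8}$, so $\xi\le N^{-1/9}$. Let
  $c_\be\bx^\be$ be the monomial of $\Gamma$ for which
  $H=\xi|c_\be|\mathbf X^\be$ is largest, and put
  $\kappa_1=1/(16\deg\Gamma)$.

  If $H\le N^{\kappa_1}$, there are $O(N^{\kappa_1})$ values of $y$ and
  we apply \eqref{eq:remez}. If $H>N^{\kappa_1}$, then
  $\norm{l\xi c_\be}=l\xi|c_\be|>N^{\kappa_1}\mathbf X^{-\be}$ for
  $1\le l\le N^{1/10}$. By Lemma~\ref{le:weyl}, applied in each
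  orthant, and the Erd\H os--Tur\'an inequality, $\xi\Gamma(\bx)$ then
  has discrepancy $O(N^{-c})$ modulo $1$.
\end{proof}

\subsection{The two sequences}

We treat both parts of Theorem~\ref{th:main} with the same notation.

In the \emph{quartic case} let $F(a,b)=a^2+b^4$ and
$\cS=\{\bx\in\Z^2:0<F(\bx)\le X\}$. Put $K=\Q(i)$, $\xi(a,b)=a+ib^2$
and $\fd=(1)$.

In the \emph{cubic case} let $\cS=\mathcal R\cap\Z^2$, and let $X$ be a
constant multiple of $Y^3$ with $F\le X$ on $\cS$. Let $a_0=F(1,0)$ and
let $\vartheta$ be a root of $F(x,1)$. Put $K=\Q(\vartheta)$,
$\xi(x,y)=a_0x-a_0\vartheta y$ and $\fd=(a_0,a_0\vartheta)$. By Gauss's
lemma $|\fd|=a_0^2$. Let $\cM=\xi(\Z^2)$, and fix an integer $m_0\ge1$
with $m_0(\fd\cap\Q\cM)\subseteq\cM$.

In both cases $\fn(\bx)=\xi(\bx)\fd^{-1}$ is an integral ideal of norm
$|F(\bx)|$. We put
\[
  Z=\#\cS,\qquad
  \cA(\fn)=g(|\fn|)\,\#\{\bx\in\cS:\fn(\bx)=\fn\}.
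\]
Thus $Z\asymp X^{3/4}$ or $Z=X^{2/3+o(1)}$. By the unit theorem, each
ideal arises from $O(\log^2X)$ points of $\cS$. We use the divisor
bound for ideals without further comment.

\begin{lemma}\label{le:sieve}
  Let $\cS'$ be the set of $\bx\in\cS$ such that $F(\bx)$ has no prime
  factor below $X^{1/20}$. Then $\#\cS'\ll Z/\log X$. Let
  $0<\eps\le1/200$ and $X\ge X_0(\eps)$. The number of $\bx\in\cS'$
  such that $F(\bx)$ has a divisor in
  \[
    \mathcal E=[X^{1/3-4\eps},X^{1/3+\eps}]\cup[X^{1/2-\eps},X^{1/2}]
  \]
  is $O(\eps Z/\log X)$, with a constant independent of $\eps$.
\end{lemma}
\begin{proof}
  Let $\varrho(m)=m^{-2}\#\{\bx\bmod m:m\mid F(\bx)\}$ and $Q=X^{3/5}$.
  We claim that
  \begin{equation}\label{eq:level}
    \sum_{m\le Q}\mu^2(m)
    \bigl|\#\{\bx\in\cS:m\mid F(\bx)\}-\varrho(m)Z\bigr|\ll ZX^{-c}.
  \end{equation}
  In the quartic case the sum is at most $Q^{1/4}X^{9/16+o(1)}$ by
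  \cite[Proposition 3.5]{FI}. In the cubic case we argue as in
  \cite{Dan}. Modulo a prime, the zeros of $F$ are the origin and at
  most three lines through it. So the indicator function of
  $m\mid F(\bx)$ is a signed sum of $X^{o(1)}$ indicator functions of
  lattices on which $m\mid F$. A lattice with shortest non-zero vector
  $v$ contributes an error $O(1+Y/|v|)$. Each $v$ occurs $X^{o(1)}$
  times, as $m\mid F(v)\ne0$. Separating $|v|\le\sqrt Q$ from
  $|v|>\sqrt Q$, we find a total error
  $X^{o(1)}(Q+Y\sqrt Q)\le Y^{19/10+o(1)}$. This proves
  \eqref{eq:level}.

  Up to $O(1/p)$, the number $p\varrho(p)$ is the number of prime
  ideals of norm $p$. We may assume $\varrho(p)<1$ for all $p$, since
  otherwise $\cS'$ is empty. Let $m\le X^{1/2}$ be squarefree with no
  prime factor below $X^{1/20}$. By the upper bound sieve of level
  $X^{1/10}$ \cite[Lemma 6.3]{IK} and the prime ideal theorem, the
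  number of $\bx\in\cS'$ with $m\mid F(\bx)$ is
  $O(\varrho(m)Z/\log X)$ plus a remainder. By \eqref{eq:level} the sum
  of the remainders over all $m$ is $O(ZX^{-c})$. The case $m=1$ gives
  the first claim. For the second, note that $\varrho(m)\ll1/m$, and
  that the sum of $1/m$ over these $m\in\mathcal E$ is
  $O(\eps+1/\log X)$.

  If the divisor is not squarefree, then $p^2\mid F(\bx)$ for a prime
  $X^{1/20}\le p\le X^{1/4}$. Either $p$ divides both coordinates, or
  the second coordinate restricts the first to $O(1)$ classes modulo
  $p^2$. Summing over $p$ gives $O(ZX^{-c})$ points.
\end{proof}

\section{Short sums with large coefficients}\label{sec:short}

In this section we prove Theorem~\ref{th:short}. Constants may depend
on $q,f,d,r,A,\delta$, and $N$ is large. An event holds \emph{with high
probability} if its probability is $1-O(N^{-c})$.

Translation does not change the $\gamma_s$, so after cutting $I$ into
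pieces we may assume that $I=[N^{9/10}]$. Taking differences shows that
$|\gamma_1|\le2^dN^A$. Let $L=\lceil(A+1)\log_qN\rceil$ and
\[
  G(t)=\e(P_0(t))\prod_{s=1}^rf_s(P_s(t)\bmod q^L)\qquad(t\in\Z).
\]
We must show that $S=\E_{t\in I}G(t)\ll N^{-c}$.

\subsection{Boxes and windows}

A \emph{box} of size $T$ is a map
\[
  \mathbf b(y,\bt)=h+h_0y+h_1t_1+\dots+h_kt_k,\qquad(y,\bt)\in[T]^{k+1},
\]
with integer coefficients. A \emph{window} $W=(s,\lambda',\lambda)$,
where $0\le\lambda'<\lambda\le L$, stands for the digits of $P_s$ with
index in $[\lambda',\lambda)$. We put
\[
  V_W=q^{\lambda-\lambda'},\quad
  Q_W=q^{-\lambda}P_s\circ\mathbf b,\quad
  \alpha_W=\gamma_sq^{-\lambda},\quad
  m_i=dh_0^{d-1}h_i.
\]
The coefficient of $y^{d-1}t_i$ in $Q_W$ is $m_i\alpha_W$.

Let $c_\be$ be the coefficients of $Q_W$, and let $|\be|$ denote the
total degree. We say that $W$ has \emph{degree at most $e$ in $t_i$} if
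\begin{equation}\label{eq:degree}
  V_W\sum\norm{c_\be}T^{|\be|}\le\frac1T,
\end{equation}
the sum being over the monomials of degree greater than $e$ in $t_i$.
This property passes to every window $W'\subseteq W$, because
$Q_{W'}=q^jQ_W$ with $j\ge0$ and $q^jV_{W'}\le V_W$.

A \emph{state} consists of a size $T=N^\tau$, windows $W_1,\dots,W_k$
that partition the $rL$ digits, integers $e_1,\dots,e_k\ge0$, and a
random box of size $T$, such that
\begin{itemize}
\item[(a)] $S=\E\,G(\mathbf b(y,\bt))+O(N^{-c})$, where $(y,\bt)$ is
  uniform and independent of $\mathbf b$;
\item[(b)] with high probability, $W_i$ has degree at most $e_i$ in
  $t_i$ for every $i$.
\end{itemize}
Only the box is random. In all our states $\tau$, $k$ and the $e_i$
will be independent of $N$ and of the polynomials, and all windows will
have length $\asymp\log N$.

Fix $\rho=\delta/4$. The variable $t_i$ is \emph{good for} a real
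number $\xi$ if $m_i\xi$ is $(T,\rho)$-minor with high probability.
When we say this of a family of numbers $\xi$, the constants are
uniform in the family.

\subsection{Lowering a degree}

\begin{lemma}\label{le:step}
  Consider a state, an index $i$ with $e=e_i\ge1$, and $\eps>0$. There
  is a state of size $T'\le N^\eps$ in which $W_i$ is subdivided into
  windows $W$ with $V_W\le T'$, each having a new variable $t_W$ and
  the degree $e-1$. The other windows keep their variables and degrees.
  Moreover:
  \begin{enumerate}
  \item If $j\ne i$ and $t_j$ is good for $\xi$, it remains so.
  \item If $e\ge2$ and $t_i$ is good for $\xi$, then so is each $t_W$.
  \item If $e=1$ and $t_i$ is good for all $a\xi+b\alpha_W$ with
    integers $1\le a\le N^\eps$, $|b|\le N^\eps$, then $t_W$ is good
    for $\xi$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  Let $T'=N^{\tau'}$, where $\tau'>0$ is small in terms of $\eps$ and
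  of the exponents of the old state, including those in the hypotheses
  of (1)--(3). Let $n$ be the number of monomials of degree at most $d$
  in $k$ variables. With $C=C(n,d)$ from Lemma~\ref{le:heilbronn}, put
  \[
    \eta=(T')^{-d-3},\qquad D^*=\eta^{-C},\qquad
    M=\lceil(D^*)^{2d}\eta^{-2}\rceil.
  \]
  Then $D^*$ and $M$ are $(T')^{O(1)}$, with exponents that do not
  depend on $\tau'$. Cut $W_i$ into $\lceil(A+2)/\tau'\rceil$ windows
  $W$ of nearly equal length. They satisfy $V_W\le T'$.

  \emph{Construction.} Choose $y^\circ,t_1^\circ,\dots,t_k^\circ\in[T]$
  and $u\in[T^{3/4}]$ uniformly, independently of each other and of the
  old box. First substitute
  \begin{equation}\label{eq:sub1}
    y=y^\circ+uy',\qquad t_j=t_j^\circ+t_j'\quad(j\ne i).
  \end{equation}
  For each $W$, consider the coefficients $\beta$ of those monomials of
  $Q_W$ which now have degree exactly $e$ in $t_i$. There are at most
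  $n$ of them. Take independent $M$-roundings $\tilde\beta$, and let
  $D_W\le D^*$ be the least positive integer with
  $\|\tilde\beta D_W^e\|\le\eta$ for all of them. With high
  probability, $\norm{\beta D_W^e}\le2\eta$ for all $\beta$ and $W$.
  Then substitute
  \begin{equation}\label{eq:sub2}
    t_i=t_i^\circ+\sum_WD_Wt_W.
  \end{equation}
  All new variables range over $[T']$. Note that the $D_W$ are
  independent of $t_i^\circ$.

  \emph{Property} (a). We have $\sum D_Wt_W\le T^{4/5}$. Averaging over
  $t_i^\circ$ removes this shift with an error $O(T^{-1/5})$. After
  that the $D_W$ no longer appear, and the shifts $uy'$ and $t_j'$ are
  removed in the same way.

  \emph{Property} (b). The substitutions have non-negative integer
  coefficients, and their values are at most $2T$ when all new
  variables equal $T'$. Hence the monomials counted in
  \eqref{eq:degree} for the old box contribute at most $2^d/T$ for the
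  new one. For $j\ne i$ there is no other contribution. For a new
  window $W$, the only other terms of degree at least $e$ in $t_W$ have
  the coefficients $\beta D_W^e$. They contribute at most
  $T'\cdot2n\eta(T')^d$. The total is at most $1/T'$.

  \emph{Goodness.} The new values of the numbers $m_j$ are
  \[
    m_j'=m_ju^{d-1}\quad(j\ne i),\qquad m_W'=m_iD_Wu^{d-1}.
  \]
  Let $m'$ be the one in question. It suffices to prove that
  \begin{equation}\label{eq:good}
    |\E\e(l\xi m')|\le1/T'\qquad(1\le l\le(T')^2).
  \end{equation}
  Indeed, the Erd\H os--Tur\'an inequality then shows that $m'\xi$
  fails to be $(T',\rho)$-minor with probability $O((T')^{\rho-2/3})$.

  Fix the old box and $y^\circ,t_1^\circ,\dots,t_k^\circ$. In case (1),
  apply \eqref{eq:weyl} to the average over $u$. In cases (2) and (3),
  each $\beta$ is a constant times $u^j$ with $j\le d-e$. The exponent
  $j=d-1$ occurs only when $e=1$, and then only for
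  $\beta=m_i\alpha_Wu^{d-1}$. Since $D_W$ is a function of the
  roundings, Lemma~\ref{le:round} bounds the conditional expectation by
  the maximum of
  \[
    M^n\abs{\E_u\e\bigl(m_i(lD\xi+b\alpha_W)u^{d-1}+Q(u)\bigr)}
  \]
  over $1\le D\le D^*$, $|b|<M$ and $\deg Q\le d-2$, where $b=0$ if
  $e\ge2$. By hypothesis, all these leading coefficients are
  $(T,\rho/2)$-minor outside an event of probability
  $O((T')^{O(1)}N^{-c})$. So \eqref{eq:weyl} gives
  $\E\e(l\xi m')\ll(T')^{O(1)}N^{-c}$ in all cases, with both exponents
  independent of $\tau'$. For small $\tau'$ this implies
  \eqref{eq:good}.
\end{proof}

We may also leave some of the windows $W$ without a variable, by
omitting them from \eqref{eq:sub2}. The assertions about the other
windows are unaffected.

\subsection{Choosing the windows}

Call $\xi$ \emph{admissible} if $\norm{l\xi}\ge N^{-1/2}$ for
$1\le l\le N^{\delta/2}$. We start from the state
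\[
  T=N^{4/5},\quad W_s=(s,0,L),\quad e_s=d,\quad
  \mathbf b=h+y+t_1+\dots+t_r,
\]
with $h$ uniform in $I$. Here $m_s=d$ and $T^{-2/3}\le N^{-1/2}$, so
every variable is good for every admissible number.

\emph{First stage.} Apply Lemma~\ref{le:step} with $\eps=\delta/2$ to
each window of degree $d$ in turn, then to each window of degree $d-1$,
and so on, until all the degrees are $1$. This takes a bounded number
of steps. By (1) and (2), every variable is still good for every
admissible number. Since $d\ge2$, every window now has
$V_W\le N^{\delta/2}$.

Let $W^*$ be the window of $P_1$ that contains the index
$\floor{\log_q(|\gamma_1|N^{1/4})}$. Let $\lambda^*$ be an index in
$W^*$ or its upper end, let $\lambda\ge0$, and let $a\ne0$ and $b$ be
integers of modulus at most $N^{\delta/2}$. We claim that
\begin{equation}\label{eq:adm}
  \begin{gathered}
  a\gamma_1q^{-\lambda^*}+b\gamma_sq^{-\lambda}
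  \text{ is admissible, unless}\\
  s=1,\quad b\ne0\quad\text{and}\quad
  q^{|\lambda-\lambda^*|}\le2\max(|a|,|b|).
  \end{gathered}
\end{equation}
To see this, let $1\le l\le N^{\delta/2}$,
$x_1=la\gamma_1q^{-\lambda^*}$ and $x_2=lb\gamma_sq^{-\lambda}$.
Suppose that $|x_1+x_2-m|<N^{-1/2}$ with $m\in\Z$. Since
$N^{-1/4-\delta}\le|x_1|\le N^{-1/4+2\delta}$, we have
$0<|x_2-m|\le N^{-1/8}$. As $\gamma_s$ is regular or zero, $m=0$. Hence
$|x_2/x_1+1|\le N^{-1/8}$. So $b\ne0$ and $\gamma_s/\gamma_1$ is
resonant, which forces $s=1$. Finally $|b/a|q^{\lambda^*-\lambda}$ lies
between $1/2$ and $2$. This proves \eqref{eq:adm}.

Let $\mu$ be a middle index of $W^*$, and put $\xi^*=\gamma_1q^{-\mu}$.

\emph{Second stage.} Fix $\eps_1>0$ with $V_{W^*}\ge N^{4\eps_1}$.
Apply Lemma~\ref{le:step} with $\eps_1$ to each window other than $W^*$
in turn. The upper end $\lambda$ of a window of $P_1$ disjoint from
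$W^*$ satisfies $q^{|\lambda-\mu|}\gg N^{2\eps_1}$. So by
\eqref{eq:adm}, (1) and (3), all new variables are good for $\xi^*$,
while a variable that has not yet been treated stays good for every
admissible number.

We reach a state with $k_0$ windows of degree $0$ and the window $W^*$
of degree $1$. We call it the \emph{penultimate state}. From now on $T$
is its size and $x$ is the variable of $W^*$.

\emph{Third stage.} Let $\eps>0$ be small in terms of $\eps_1$, $k_0$
and the exponents of the penultimate state. Apply Lemma~\ref{le:step}
to $W^*$ with this $\eps$. Give no variable to the pieces that come
within $2\eps\log_qN$ of $\mu$, and let $R$ be their union. Then
$V_R\ll N^{6\eps}$, and $R$ extends at least $2\eps\log_qN-1$ digits on
each side of $\mu$. By \eqref{eq:adm} and (3), the variables of the
other pieces are good for $\xi^*$.

The final box has size $T'$ and variables $y',t_1,\dots,t_k$, of which
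$t_1,\dots,t_{k_0}$ come from the penultimate state. We may assume that
$k>d$. The digits are partitioned into $R,W_1,\dots,W_k$. With high
probability each $W_i$ has degree $0$ in $t_i$, and every $t_i$ is good
for $\xi^*$.

\subsection{The remaining window}

Write $Q_R$ in the variables of the penultimate state and delete the
monomials of degree at least $2$ in $x$. We get a polynomial $Q=ax+b$,
where $a$ and $b$ do not involve $x$. We also regard $Q$ as a
polynomial in the final variables. As $R\subseteq W^*$, with high
probability $\norm{Q-Q_R}\le2^d/(TV_R)$ throughout the final box.
Likewise $Q_{W_i}$ is within $1/(T'V_{W_i})$, modulo $1$, of its value
at $t_i=0$.

Apply Lemma~\ref{le:carry} to each $f_s$ with these approximations.
Since $k>d$, each monomial of $P_0\circ\mathbf b$ misses some $t_i$.
Hence $G\circ\mathbf b$ is a sum of $O(1)$ terms $\Phi(Q)\prod_iG_i$,
where $|G_i|\le1$ and $G_i$ does not depend on $t_i$. After adding a
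constant to $b$, we have
$\Phi(z)=\mathbf 1_{\mathcal J}(\{z\})f(\floor{V_R\{z\}})$. We remove
the $G_i$ by $k$ applications of the Cauchy--Schwarz inequality. For
one of the functions $\Phi$ this gives
\begin{equation}\label{eq:box}
  |S|^{2^k}\ll N^{-c}+
  \E\prod_{\omega\in\{0,1\}^k}\mathcal C^{|\omega|}\Phi(Q_\omega),
  \qquad
  Q_\omega=Q(y',t_1^{(\omega_1)},\dots,t_k^{(\omega_k)}),
\end{equation}
where $y'$ and the $t_i^{(0)},t_i^{(1)}$ are independent and uniform in
$[T']$.

\emph{A common shift.} Let $x^\circ,y^\circ\in[T]$ be the offsets of
$x$ and $y$ in the third stage. We have
$Q_\omega=a_{\omega'}x^\circ+b_\omega$, where $a_{\omega'}$ and
$b_\omega$ are independent of $x^\circ$. The number $a_{\omega'}$ is a
value of $a$. It depends on $\omega$ only through
$\omega'=(\omega_1,\dots,\omega_{k_0})$, and it does not involve the
integers $D_W$ of the third stage. As a polynomial in $y^\circ$ it has
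degree $d-1$ and leading coefficient $m_x\alpha_R$, where $m_x$ belongs
to the variable $x$. By \eqref{eq:adm} the number $\alpha_R$ is
admissible, so $m_x\alpha_R$ is $(T,\rho)$-minor with high probability.

Let $V=N^{7\eps}$. Suppose that $|l_{\omega'}|\le V^4$ and
$\sum l_{\omega'}\ne0$. By \eqref{eq:weyl} in the variable $y^\circ$
and the Erd\H os--Tur\'an inequality,
\[
  \Bigl\|\sum_{\omega'}l_{\omega'}a_{\omega'}\Bigr\|\ge T^{-1/2}
\]
outside an event of probability $O(N^{-c})$, where $c$ depends only on
the penultimate state. There are $O(V^{2^{k_0+2}})$ vectors $\bl$. As
$\eps$ is small, with high probability the inequality holds for all of
them, and then
$\E_{x^\circ}\e(x^\circ\sum l_{\omega'}a_{\omega'})\ll T^{-1/2}$. Fix
everything except $x^\circ$, and apply Lemma~\ref{le:invariance} to
$\bY=(a_{\omega'}x^\circ)_{\omega'}$, with $n=2^{k_0}$ and $\mathbb S$
the diagonal. The product in \eqref{eq:box} is a step function of $\bY$
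with at most $2^kV_R\le V$ arcs in each coordinate. Therefore, with an
error $O(N^{-c})$, we may replace each $Q_\omega$ in \eqref{eq:box} by
$Q_\omega+z$, where $z\in\T$ is uniform and independent of the rest.

\emph{Passing to a very short window.} Let $w=\floor{\eps'\log_qN}$,
where $\eps'>0$ is small in terms of all previous constants. Let
$\lambda$ be the upper end of $R$ and put $J=q^{\lambda-\mu}$, so that
$J\alpha_R=\xi^*$. Put $Y_\omega=J(Q_\omega+z)\in\T$. Replace $z$ by
$z+j/(Jq^w)$ and average over $0\le j<q^w$.

This shift does not change the digits of $R$ below $\mu-w$. It adds
$j$, modulo $q^w$, to the block $\floor{q^wY_\omega}$ of digits in
$[\mu-w,\mu)$. As $j$ increases, the higher digits change at most once
and $\mathbf 1_{\mathcal J}$ changes at most twice. A bounded step
function on $\Z/q^w\Z$ with $O(1)$ jumps has Fourier coefficients of
total modulus $O(w)$. Hence
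\begin{equation}\label{eq:psi}
  |S|^{2^k}\ll N^{-c}+w\,\E\Psi(\bY),\qquad
  \Psi(\bY)=\Bigl\|\prod_\omega\mathcal C^{|\omega|}
  \phi_w(\floor{q^wY_\omega}+\cdot\,)\Bigr\|_{U^2},
\end{equation}
where now $\bY=(Y_\omega)_\omega$.

\emph{The Gowers norm.} Let
$\mathbb S=\{(z_0+\omega\cdot\mathbf z)_\omega:
z_0\in\T,\ \mathbf z\in\T^k\}$. Suppose that $|l_\omega|\le q^{4w}$ and
that $\bl$ does not annihilate $\mathbb S$. If $\sum l_\omega\ne0$,
then $\E\e(\bl\cdot\bY)=0$ by the average over $z$. Otherwise
$l=\sum_{\omega_i=1}l_\omega$ is non-zero for some $i$. Regard
$\bl\cdot\bY$ as a polynomial in $y',\bt^{(0)},\bt^{(1)}$. Its
coefficient of $(y')^{d-1}t_i^{(1)}$ is $lm_i\xi^*$, because the
monomials deleted from $Q_R$ have degree at most $d-2$ in $y$. Since
$t_i$ is good for $\xi^*$ and $|l|\le(T')^{\rho/2}$, \eqref{eq:weyl}
gives $\E\e(\bl\cdot\bY)\ll N^{-c}$ with $c$ independent of $\eps'$.
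For small $\eps'$, Lemma~\ref{le:invariance} with $V=q^w$ yields
\[
  \E\Psi(\bY)=\E\Psi(\bY+\bZ)+O(q^{-w}).
\]
The law of $\bZ$ is invariant under adding
$(q^{-w}\omega\cdot\mathbf h)_\omega$ for
$\mathbf h\in(\Z/q^w\Z)^k$. The average of $\Psi^4$ over these shifts
is a Gowers average of $2^{k+2}$ translates of $\phi_w$. By H\"older's
inequality and Lemma~\ref{le:gowers},
\[
  \E\Psi(\bY+\bZ)\le\norm{\phi_w}_{U^{k+2}}^{2^k}\ll q^{-cw}.
\]
With \eqref{eq:psi} this gives $S\ll N^{-c}$, and
Theorem~\ref{th:short} is proved.\qed

\section{Sums of type II}\label{sec:II}

\begin{proposition}\label{pr:II}
  Let $0<\eps\le1/200$. There is $c>0$ such that
  \[
    \sum_\fa\ \sum_{X^{1/3+\eps}\le|\fb|\le X^{1/2-\eps}}
    u(\fa)u'(\fb)\cA(\fa\fb)\ll ZX^{-c},
  \]
  uniformly in $\theta$, $\cS$ and coefficients $|u|,|u'|\le1$.
\end{proposition}

\subsection{Reduction to primitive elements}

Restrict $\fb$ to one ideal class and $|\fb|$ to a dyadic range. Fix an
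integral ideal $\fc$ in the inverse class, with $\fc=(1)$ in the
quartic case. For each $\fb$ choose a generator $\beta$ of $\fb\fc$
whose conjugates have comparable moduli. Then $\fb\mid\fn(\bx)$ if and
only if $\xi(\bx)=\alpha\beta$ with $\alpha\in\fd\fc^{-1}$, and
$\alpha$ determines $\fa$.

Let $h$ be the product of the contents of $\alpha\in\fd\fc^{-1}$ and
$\beta\in\fc$. Then $h\mid\fn(\bx)$. This means that
$h\mid\gcd(a,b^2)$ in the quartic case, and it implies
$h\mid m_0\gcd(x,y)$ in the cubic case. So for $E\le X^{1/10}$ the
terms with $h>E$ contribute at most $ZX^{o(1)}/E$. In the other terms
we fix the two contents and divide by them. We obtain sums
\[
  \Sigma=\sum_{\alpha,\beta\text{ primitive}}
  u_\alpha u'_\beta\,G(h\alpha\beta),\qquad
  G(\zeta)=\sum_{\bx\in\cS,\ \xi(\bx)=\zeta}g(F(\bx)),
\]
where $|u_\alpha|,|u'_\beta|\le1$, all conjugates of $\beta$ have
modulus $\asymp M^{1/[K:\Q]}$, and
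\[
  X^{1/3+\eps/2}\le M\le X^{1/2-\eps}.
\]
It suffices to find $c_1=c_1(\eps)>0$ such that $\Sigma\ll ZX^{-c_1}$
for $h\le X^{c_1}$. We can then take $E=X^{\min(c_1,\eps)/10}$.

\subsection{The quartic case}

Write $w=h\alpha$, $z=\beta$ and $C=X^{1/4}$. By the Cauchy--Schwarz
inequality,
\[
  |\Sigma|^2\ll\frac XM\sum_{z_1,z_2}\Bigl|\sum_{w,c_1,c_2}
  g(|wz_1|^2)\overline{g(|wz_2|^2)}\Bigr|.
\]
Here $z_1,z_2$ are primitive with $|z_j|^2\asymp M$. The inner sum is
over all $w\in\Z[i]$ and $c_1,c_2\in\Z$ with $\Im(wz_j)=c_j^2$ and
$0<|wz_j|^2\le X$. Call a part of the sum over $z_1,z_2$
\emph{negligible} if it is $O(MC^2X^{-c})$. We must show that the whole
sum is negligible.

Let $\Delta=\Im(\overline z_1z_2)$. If $\Delta=0$, then $z_2=\pm z_1$.
These terms contribute at most $X^{3/4+o(1)}$, which is negligible.
Each $\Delta\ne0$ comes from $O(M)$ pairs, since $z_1$ and $\Delta$
determine $z_2$ modulo $\Z z_1$. For $\Delta\ne0$ we have, as in
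\cite{FI},
\[
  w=w(\bc)=(c_2^2\overline z_1-c_1^2\overline z_2)/\Delta.
\]
As $z_1$ and $z_2$ are primitive, $z_2\equiv\rho z_1\bmod\Delta$ for a
rational integer $\rho$ coprime to $\Delta$. Thus $w(\bc)\in\Z[i]$ if
and only if
\begin{equation}\label{eq:cong}
  c_2^2\equiv\rho c_1^2\bmod\Delta.
\end{equation}

\emph{Decomposition into lattices.} Let $p^k\,\|\,\Delta$ and $2j<k$.
The solutions of \eqref{eq:cong} modulo $p^k$ with $p^j\,\|\,\bc$ form
the disjoint union of the sets
$p^j\cL_\omega\setminus p^j(\cL_\omega\cap p\Z^2)$. Here $\omega$ runs
over the square roots of $\rho$ modulo $p^{k-2j}$, of which there are
at most four, and $\cL_\omega$ is the lattice
$c_2\equiv\omega c_1\bmod p^{k-2j}$. The remaining solutions form
$p^{\lceil k/2\rceil}\Z^2$. Hence the indicator function of
\eqref{eq:cong} is a signed sum of $X^{o(1)}$ indicator functions of
lattices $\cL$. Each $\cL$ consists of solutions and has index at least
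$|\Delta|$. We estimate the sum over $\bc\in\cL$ for each triple
$(z_1,z_2,\cL)$. Let $v=(v_1,v_2)$ be a shortest non-zero vector of
$\cL$, and write
\[
  \zeta_j=w(v)z_j=a_j+iv_j^2,\qquad
  |v|^2\ll|\zeta_1|\asymp|\zeta_2|\ll|v|^2M/|\Delta|.
\]

\emph{Counting triples.} Fix $j$ and $(a_j,v_j)$. The number of triples
with $V\le|v|\le2V$ is at most
\begin{equation}\label{eq:mult}
  X^{o(1)}V\bigl(1+M\gcd(a_j,v_j^2)^{1/2}/|\zeta_j|\bigr).
\end{equation}
Indeed, say $j=1$. There are $X^{o(1)}$ choices for the divisor $z_1$
of $\zeta_1$, and each determines $w=w(v)$. The integer $n=\cont(w)$
divides $a_1$, $v_1^2$ and $v_2^2$. So there are $O(V/\sqrt n)$ choices
for $v_2$. Finally $z_2$ lies on the line $\Im(wz_2)=v_2^2$, whose
integer points are spaced by $|w|/n\asymp|\zeta_1|/(n\sqrt M)$. This
leaves $O(1+Mn/|\zeta_1|)$ choices.

If $|v|^2\le|\Delta|$, then $a_j\ll M$. Summing \eqref{eq:mult}, with
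$j$ chosen so that $v_j\ne0$, gives
\begin{equation}\label{eq:shortv}
  \#\{(z_1,z_2,\cL):|v|\le V,\ |v|^2\le|\Delta|\}\le X^{o(1)}MV^2.
\end{equation}

\emph{The trivial bound.} The points $\bc$ in our sum are non-zero and
satisfy $|c_j|\le C$. From $|w|\ll C^2/\sqrt M$ we get
$c_2^2-c_1^2|z_2/z_1|\ll C^2|\Delta|/M$. So they lie in two symmetric
convex sets of diameter $O(C)$ and area $O(C^2\sqrt{|\Delta|/M})$. The
number of such points in $\cL$ is
\[
  \ll\frac{C^2}{\sqrt{M|\Delta|}}+\frac C{|v|}.
\]
If $|v|^2>|\Delta|$, the first term dominates. By \eqref{eq:shortv},
the sum of $C/|v|$ over the other triples is at most
$X^{o(1)}M^{3/2}C$, which is negligible. Now let $H$ be a fixed
positive power of $X$. The sum of the first term is at most
$X^{o(1)}MC^2/\sqrt H$ over the triples with $|\Delta|<M/H$, and also
over any set of $X^{o(1)}M^2/H$ other triples. All such sets of triples
are therefore negligible.

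\emph{Generic triples.} Let $\Gamma(a,b)=p_0(a^2+b^4)^{d_0}$ and
$d=4d_0$. Let $\kappa\le1/100$ be valid in both parts of
Lemma~\ref{le:generic}. Put $N=X^{\eps/4}$ and $\delta=\kappa$, and let
$\sigma$ be given by Theorem~\ref{th:short} with $r=2$ and $A$ large in
terms of $d_0$ and $\eps$. Take $H=N^{\min(\kappa,\sigma)/20}$. We
discard the following triples in turn.
\begin{itemize}
\item Those with $|\Delta|<M/H$.
\item Those with $|v|>H\sqrt M$. Each has $O(C^2/(H^2M))$ points $\bc$.
\item Those with $|v|<\sqrt M/H$. They are covered by
  \eqref{eq:shortv}.
\item Those with $v_1v_2=0$. Here $\Delta$ divides the square $|v|^2$,
  so there are at most $X^{o(1)}HM^{3/2}$ of them.
\item Those for which $\Gamma(a_j,v_j)$ is not regular for some $j$.
  The point $(a_j,v_j)$ lies in a box $a_j\ll H^3M$,
  $0<|v_j|\le H\sqrt M$, on which $\gcd(a_j,v_j^2)$ has mean
  $X^{o(1)}$. By \eqref{eq:mult} it comes from at most
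  $X^{o(1)}H^3\sqrt M\gcd(a_j,v_j^2)^{1/2}$ triples. By
  Lemma~\ref{le:generic}(i) and the Cauchy--Schwarz inequality, there
  are at most $X^{o(1)}M^2H^7N^{-\kappa/2}$ such triples.
\item Those for which $|z_2/z_1|^{2d_0}$ is resonant. By
  Lemma~\ref{le:generic}(ii) in the variable $z_2$, there are at most
  $X^{o(1)}M^2N^{-\kappa}$ of them.
\end{itemize}

Take a remaining triple and $\bc\in\cL$. Then $w(\bc+tv)$ is a
quadratic polynomial in $t$ with leading coefficient $w(v)$. It has
coefficients in $\Z[i]$, because $\bc$, $v$ and $\bc+v$ satisfy
\eqref{eq:cong}. The two polynomials $P(|w(\bc+tv)z_j|^2)\in\Z[t]$ have
degree $d$ and leading coefficients $\Gamma(a_j,v_j)$. The ratio of
these is $|z_2/z_1|^{2d_0}$, so they form a generic pair. The
conditions $0<|wz_j|^2\le X$ define $O(1)$ intervals in $t$, and
$N|v|\le C$. By \eqref{eq:lines} the sum over $\cL$ is
\[
  \ll N^{-\sigma}\bigl(C^2/|\Delta|+C/|v|\bigr)\ll N^{-\sigma}HC^2/M.
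\]
There are at most $X^{o(1)}M^2$ triples, so the total is negligible.
This proves Proposition~\ref{pr:II} in the quartic case.

\subsection{The cubic case}

Fix bases of $\fc$ and $\fd\fc^{-1}$, and identify both with $\Z^3$.
Since $F\ge Y^3/B_0$ on $\cS$, all conjugates of $\xi(\bx)$ have
modulus $\asymp Y$. Put
\[
  B=M^{1/3},\qquad U=Y/(hB),\qquad D_0=B^2/U.
\]
The non-zero terms of $\Sigma$ have $|\beta|\asymp B$ and
$|\alpha|\asymp U$. The range of $M$ gives $D_0\gg Y^{3\eps/2}$ and
$B/D_0\gg Y^{2\eps}/h$. By the Cauchy--Schwarz inequality,
$|\Sigma|^2\ll U^3\Sigma_1$, where
\[
  \Sigma_1=\sum_{\beta_1,\beta_2}u'_{\beta_1}\overline{u'_{\beta_2}}
  \sum_{\alpha\text{ primitive}}
  G(h\alpha\beta_1)\overline{G(h\alpha\beta_2)}.
\]
As $U^6D_0^2=(Y/h)^4$, it suffices to show that
$\Sigma_1\ll U^3D_0^2X^{-c}$. The products $\alpha\beta$ lie in the
lattice $\fd\cap\Q\cM$ of rank $2$. So the terms with
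$\beta_2=\pm\beta_1$ contribute at most
$X^{o(1)}(UB)^2=X^{o(1)}U^3D_0$, which is acceptable.

\emph{Eliminating $\alpha$.} We follow \cite{HB}. Let $\ell:K\to\Q$ be
a linear form with kernel $\Q\cM$ and integer values on $\fd$. Then
$\ell(\alpha\beta)$ is the scalar product of $\alpha$ and $L\beta$, for
a non-singular integer matrix $L$. Put
$[\beta_1,\beta_2]=L\beta_1\times L\beta_2\in\fd\fc^{-1}$. For
independent $\beta_1,\beta_2$, the primitive solutions of
$\ell(\alpha\beta_1)=\ell(\alpha\beta_2)=0$ are
$\alpha=[\beta_1,\beta_2]/D$ with $D=\pm\cont[\beta_1,\beta_2]$. By
M\"obius inversion, the rest of $\Sigma_1$ is
\begin{equation}\label{eq:cubic}
  \sum_{D\ne0}\sum_{k\ge1}\mu(k)
  \sum_{Dk\,\mid\,[\beta_1,\beta_2]}
  u'_{\beta_1}\overline{u'_{\beta_2}}\,J(\beta_1,\beta_2),
\end{equation}
where $J(\beta_1,\beta_2)=G(h\alpha\beta_1)\overline{G(h\alpha\beta_2)}$
and $\alpha=[\beta_1,\beta_2]/D$. The non-zero terms have
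$|\alpha|\asymp U$ and $D\ll D_0$.

Given $D$ and $\alpha$, the vector $\beta_1\times\beta_2$ is
determined. Its orthogonal lattice has covolume
$\asymp U/\cont(\alpha)$ and contains two independent vectors of length
$O(B)$. So there are $O(D_0\cont(\alpha))$ choices for $\beta_1$. Since
$\beta_1$ is primitive of length $\asymp B$, there are then $O(1)$
choices for $\beta_2$. Summing over the $\alpha$ divisible by $k$, we
see that each pair $(D,k)$ has $O(D_0U^3/k^2)$ non-zero terms. Let $H$
be a small power of $Y$, to be fixed below, and assume that $h\le H$.
With an error $O(U^3D_0^2/H)$ we may restrict \eqref{eq:cubic} to
$k\le H$ and $|D|\ge D_0/H$.

\emph{Eliminating the coefficients.} Put $m=m_0k|D|$ and split
$\beta_1,\beta_2$ into classes $\rho_1,\rho_2$ modulo $m$. Since
$\beta_2$ is primitive and $Dk$ divides
$(\det L)\,\beta_1\times\beta_2$, each $\rho_2$ is paired with $O(m)$
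classes $\rho_1$. Let $\beta_j$ now run over all points of the class
$\rho_j$ in a cube of side $\asymp B$ which is centred at $0$ and
contains the support of $u'$. By the Cauchy--Schwarz inequality in
$\beta_1$, a pair of classes contributes $O((B/m)^6\Theta^{1/2})$,
where
\[
  \Theta=\E_{\beta_2,\beta_2'}\bigl|\E_{\beta_1}
  J(\beta_1,\beta_2)\overline{J(\beta_1,\beta_2')}\bigr|.
\]

\emph{Summing along lines.} Let $N=Y^{\eps/3}$, and let $\nu\in\fc$
have coordinates of modulus at most $N$. Replace $\beta_1$ by
$\beta_1+tm\nu$, and note that $N^2m\le B$. Then $h\alpha\beta_1$ and
$h\alpha\beta_2$ become polynomials in $t$ of degree at most $2$ and
$1$. The coefficient of $t^2$ in the first is
$hk^2m_0^2D[\nu,\beta_2]\nu$. Both polynomials take values in $\Q\cM$.
Their non-constant coefficients lie in $m_0\fd$, and therefore in
$\cM$. The same holds with $\beta_2'$ in place of $\beta_2$.

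Hence either the summand of $\Theta$ vanishes on the whole line, or the
four arguments of $G$ have the form $\xi(\bx_s(t))$ with
$\bx_s\in\Z[t]^2$. In the latter case the summand is as in
Theorem~\ref{th:short} on $O(1)$ intervals, with $r=4$, $d=6d_0$ and
$P_s=P\circ F\circ\bx_s$. The coefficients of $t^d$ are
\begin{equation}\label{eq:tuple}
  (hk^2)^{3d_0}\bigl(\Gamma(D,\nu,\beta_2),\ 0,\
  \Gamma(D,\nu,\beta_2'),\ 0\bigr),
\end{equation}
where
\[
  \Gamma(D,\nu,\beta)
  =p_0\,F\bigl(\xi^{-1}(m_0^2D[\nu,\beta]\nu)\bigr)^{d_0}.
\]
This is a fixed integer polynomial in seven variables with
$\Gamma(0)=0$. It does not vanish when $D\ne0$ and $\nu,\beta$ are
independent.

Let $\kappa\le1/100$ be valid in both parts of Lemma~\ref{le:generic}.
Put $\delta=\kappa/2$, let $\sigma$ be given by Theorem~\ref{th:short}
with $A$ large in terms of $d_0$ and $\eps$, and take
$H=N^{\min(\kappa,\sigma)/(20d_0)}$. Let $\pi(D,k,\rho_2)$ be the
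proportion of $(\nu,\beta_2,\beta_2')$ for which \eqref{eq:tuple} is
not $(N,\delta)$-generic. By \eqref{eq:lines},
\[
  \Theta\ll N^{-\sigma}+\pi(D,k,\rho_2).
\]
We have $(hk^2)^{3d_0}\le N^{\kappa/2}$. So the first and third entries
of \eqref{eq:tuple} are $(N,\delta)$-regular as soon as the two values
of $\Gamma$ are $(N,\kappa)$-regular. On averaging over all $m^3$
classes $\rho_2$, each of $\beta_2$ and $\beta_2'$ has a distribution
comparable to the uniform one on the cube. Apply
Lemma~\ref{le:generic}(i) to $\Gamma$, and Lemma~\ref{le:generic}(ii)
to $\Gamma(D,\nu,\beta_2')/\Gamma(D,\nu,\beta_2)$ as a polynomial in
$\beta_2'$. For each $k$ this gives
\[
  \sum_D\E_{\rho_2}\pi(D,k,\rho_2)\ll D_0N^{-\kappa}.
\]
Since $B^6/D_0=U^3D_0^2$, the restricted sum \eqref{eq:cubic} is
\[
  \ll\sum_{k,D}\frac{B^6}{m^2}\,
  \E_{\rho_2}\bigl(N^{-\sigma}+\pi(D,k,\rho_2)\bigr)^{1/2}
  \ll\frac{H^2B^6}{D_0}N^{-\min(\kappa,\sigma)/2}
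  \ll\frac{U^3D_0^2}H.
\]
This completes the proof of Proposition~\ref{pr:II}.\qed

\section{Sums of type I}\label{sec:I}

\begin{proposition}\label{pr:I}
  There is $c>0$ such that, uniformly in $\theta$ and $\cS$,
  \[
    \sum_{|\fr|\le X^{2/5}}\Bigl|\sum_{\fr\mid\fn}\cA(\fn)\Bigr|
    \ll ZX^{-c}.
  \]
\end{proposition}
\begin{proof}
  Let $N=X^{1/100}$. In the quartic case let $\cV$ be the set of
  integer vectors $(a,0)$ with $|a|\le X^{1/2}/N$. In the cubic case
  let $\cV=\Z^2\cap[-Y/N,Y/N]^2$. In both cases
  $\xi(\bx+v)=\xi(\bx)+\xi(v)$ for $v\in\cV$. The polynomial
  $P(F(\bx+tv))$ in $t$ has degree at most $d=[K:\Q]\,d_0\ge2$, and its
  coefficient of $t^d$ is $\Gamma(v)=p_0F(v)^{d_0}$. Let
  $\kappa\le1/100$ be given by Lemma~\ref{le:generic}(i). Put
  \[
    \cV_\fr=\{v\in\cV\setminus\{0\}:\fr\mid\fn(v)\}.
  \]
  This set is non-empty by the pigeonhole principle, as
  $\#\cV\gg X^{0.49}$.

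  Suppose that $\Gamma(v)$ is $(N,\kappa)$-regular for some
  $v\in\cV_\fr$. Apply \eqref{eq:lines} to
  $\cL=\{\bx:\fr\mid\fn(\bx)\}$. The inner sum is
  $O(N^{-\sigma}\#(\cL\cap\cS^+))$, where $\cS^+$ is a fixed box with
  $ZX^{o(1)}$ points. By the divisor bound, these ideals $\fr$
  contribute at most $N^{-\sigma}ZX^{o(1)}$.

  For the other ideals, cover $\cS$ by $X^{o(1)}Z/\#\cV$ sets whose
  differences lie in $\cV$. Each of these sets contains at most
  $1+\#\cV_\fr\le2\#\cV_\fr$ points with $\fr\mid\fn(\bx)$. Each
  $v\ne0$ belongs to $X^{o(1)}$ sets $\cV_\fr$, and only vectors with
  $\Gamma(v)$ not regular occur. By Lemma~\ref{le:generic}(i), these
  ideals contribute at most $N^{-\kappa}ZX^{o(1)}$.
\end{proof}

\section{Proof of the main results}\label{sec:end}

We apply Harman's method \cite[Chapter 3]{Ha} to the ideals of $K$. Fix
$0<\eps\le1/200$ and put
\[
  z=X^{1/6-2\eps},\qquad\mathcal I=[X^{1/3+\eps},X^{1/2-\eps}].
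\]
Order the prime ideals by norm, breaking ties arbitrarily, and denote
the order by $\prec$. Let $\psi(\fn,z)$ be the indicator function of
the ideals with no prime factor of norm less than $z$. Let
$\psi(\fn,\fp)$ be that of the ideals with no prime factor $\prec\fp$.

Propositions~\ref{pr:II} and~\ref{pr:I} remain true with coefficients
of size $X^{o(1)}$. In a sum of type II we may also impose a condition
$\fp\prec\fp'$, where $\fp$ is attached to one factor and $\fp'$ to the
other. Indeed, if $i,j\in[0,X^2]$ are their ranks in the order, then
\[
  \mathbf 1_{i<j}=\int_0^1\e(jx)\e(-ix)\sum_{1\le l\le X^2}\e(-lx)\,dx,
\]
which separates the variables at the cost of a factor $O(\log X)$.

We first show that, for $|u|\le1$,
\begin{equation}\label{eq:fund}
  \sum_{|\fm|<X^{1/3+\eps}}u(\fm)\sum_\fn\psi(\fn,z)\cA(\fm\fn)
  \ll ZX^{-c}.
\end{equation}
Write $\psi(\fn,z)$ as the sum of $(-1)^j$ over the divisors
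$\fp_1\cdots\fp_j$ of $\fn$ with $\fp_1\succ\dots\succ\fp_j$, all of
norm less than $z$. The terms with
$|\fm\fp_1\cdots\fp_j|<X^{1/3+\eps}$ are covered by
Proposition~\ref{pr:I}. In any other term, let $i$ be the least index
such that $\fb=\fm\fp_1\cdots\fp_i$ has norm at least $X^{1/3+\eps}$.
Then $|\fb|\in\mathcal I$. The only condition that links $\fb$ with its
cofactor is $\fp_{i+1}\prec\fp_i$, where we use the rank $0$ for
$\fp_{i+1}$ if $i=j$. So Proposition~\ref{pr:II} applies, and
\eqref{eq:fund} follows.

By two applications of Buchstab's identity, the indicator function of
the ideals $\fn$ with no prime factor of norm at most $X^{1/2}$ is
\begin{multline*}
  \psi(\fn,z)
  -\sum_{\substack{\fn=\fp\fm\\z\le|\fp|\le X^{1/3}}}\psi(\fm,z)\\
  +\sum_{\substack{\fn=\fp\fp'\fm,\ \fp'\prec\fp\\
      z\le|\fp'|\le|\fp|\le X^{1/3}}}\psi(\fm,\fp')
  -\sum_{\substack{\fn=\fp\fm\\X^{1/3}<|\fp|\le X^{1/2}}}\psi(\fm,\fp).
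\end{multline*}
For $X^{1-\eps}<|\fn|\le X$ this detects the prime ideals. Multiply by
$\cA(\fn)$ and sum over all $\fn$. The ideals with
$|\fn|\le X^{1-\eps}$ contribute $O(ZX^{-\eps/2})$ in absolute value.
The first two terms are covered by \eqref{eq:fund}.

In the last two terms write $\fn=\fb\fm$, so that
$X^{1/3-4\eps}\le|\fb|\le X^{2/3}$. Proposition~\ref{pr:II} covers the
part with $|\fb|\in\mathcal I$. With the two factors exchanged, it also
covers the part with $|\fb|\notin\mathcal I$ and $|\fm|\in\mathcal I$.
In what remains, if $|\fn|>X^{1-\eps}$, the smaller of $|\fb|$ and
$|\fm|$ lies in the set $\mathcal E$ of Lemma~\ref{le:sieve}. All prime
factors of $\fn$ have norm at least $z$. So each $\fn$ occurs $O(1)$
times, and $|\fn|$ has no prime factor below $z^{1/3}\ge X^{1/20}$.
Lemma~\ref{le:sieve} now gives
\[
  \sum_\fp\cA(\fp)=O\Bigl(\frac{\eps Z}{\log X}\Bigr)
  +O_\eps\bigl(ZX^{-c(\eps)}\bigr).
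\]
At most $X^{1/2+o(1)}$ points of $\cS$ make $F$ a square or higher
power of a prime. Since $\eps$ is arbitrary, we conclude that
\begin{equation}\label{eq:final}
  \sum_{\substack{\bx\in\cS\\F(\bx)\text{ prime}}}g(F(\bx))
  =o\Bigl(\frac Z{\log X}\Bigr).
\end{equation}

We have $\log F(\bx)=\log X+O(\log\log X)$ for all but $O(Z/\log^2X)$
points of $\cS$. By Lemma~\ref{le:sieve}, $F$ is prime at $O(Z/\log X)$
points. So \eqref{eq:final} gives
$\sum_{\bx\in\cS}\Lambda(F(\bx))g(F(\bx))=o(Z)$. In the quartic case
the four quadrants contribute equally, and the axes contain
$O(X^{1/2})$ points. This proves Theorem~\ref{th:main}.

Finally, let $\gcd(m,q-1)=1$. For $1\le j<m$ the function
$f(n)=\e(js_q(n)/m)$ is proper, because $(q-1)j/m\notin\Z$. Apply
\eqref{eq:final} to these functions with $\theta=0$, and detect the
congruence $s_q(P(p))\equiv r\bmod m$ by orthogonality. By
\eqref{eq:FI} and \eqref{eq:HB}, the number of pairs giving a prime is
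$\gg Z/\log X$ in both cases. This proves Theorem~\ref{th:digits}.\qed

\end{document}
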